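# McKay bijections that do not increase degrees: a proof of Giannelli's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a finite group and $P$ a Sylow $p$-subgroup of $G$. We prove that there is a bijection from the irreducible characters of $G$ of $p'$-degree to those of $N_G(P)$ that never increases degrees. This strengthening of the McKay conjecture was proposed by Giannelli. For arbitrary finite groups it was known only for $p=2$. We also disprove a degree criterion for the normality of $P$ suggested by Navarro.

## 1. Introduction

Write $\mathrm{Irr}_{p'}(G)$ for the set of irreducible characters of $G$ of degree prime to $p$. Cabanes and Späth [CS26] completed the proof of McKay's conjecture that $|\mathrm{Irr}_{p'}(G)|=|\mathrm{Irr}_{p'}(N_G(P))|$. Our main result is the refinement conjectured by Giannelli [Gi, Conjecture A].

**Theorem A.** *Let $G$ be a finite group, $p$ a prime and $P\in\mathrm{Syl}_p(G)$. There is a bijection*
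$$\Omega:\mathrm{Irr}_{p'}(G)\to\mathrm{Irr}_{p'}(N_G(P))\quad\text{with}\quad \Omega(\chi)(1)\le\chi(1)\ \text{ for all }\chi .$$
*More generally, if $Z\trianglelefteq G$ and $\theta\in\mathrm{Irr}(Z)$ is $P$-invariant, there is such a bijection $\mathrm{Irr}_{p'}(G|\theta)\to\mathrm{Irr}_{p'}(ZN_G(P)|\theta)$.*

**Corollary B.** *For every strictly increasing function $f:\mathbb N\to\mathbb R$,*
$$\sum_{\chi\in\mathrm{Irr}_{p'}(G)}f(\chi(1))\ \ge\sum_{\psi\in\mathrm{Irr}_{p'}(N_G(P))}f(\psi(1)),$$
*with equality if and only if $N_G(P)$ has a normal complement in $G$.*

### Previous results

Giannelli [Gi] proved his conjecture for symmetric groups. For $p$-solvable groups it follows from work of Turull, Rizo and Geck (see [Gi, §1]). Linckelmann [Li] proved a block version for cyclic and Klein four defect groups.

Hung, Martínez and Navarro [HMN] reduced the conjecture to an inductive condition on quasisimple groups. They verified this condition for $p=2$, in defining characteristic, and for sporadic groups, exceptional groups of Lie type and exceptional covers. See [GT] for further work on sporadic groups. They also conjectured the case $f(x)=x^2$ of Corollary B, which Law [La] has since proved.

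### What is new

For odd $p$, the inductive condition remained open for classical groups in non-defining characteristic, and for alternating groups and their double covers. In these families many local degrees exceed the smallest nontrivial global degree, so the main method of [HMN] does not apply. We settle both families.

For classical groups, the key step is a degree bound for Lusztig restriction (Proposition 3.4). For alternating groups, we remove cores using the $\mathfrak{sl}_2$-actions on partitions and then match the characters of small degree directly. Theorem A depends on the classification of finite simple groups through [CS26] and [HMN].

The motivation given in [HMN] is the question whether character degrees detect the normality of $P$. Navarro [N04] suggested that $P\trianglelefteq G$ might be equivalent to
$$\Big(\sum_{\chi\in\mathrm{Irr}_{p'}(G)}\chi(1)^2\Big)_{p'}=|G|_{p'}.\tag{1.1}$$

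**Proposition C.** *There is a solvable group that satisfies (1.1) for $p=2$ and has no normal Sylow $2$-subgroup.*

## 2. The inductive condition

Let $S$ be quasisimple with $p$ dividing $|S/Z(S)|$. Let $P\in\mathrm{Syl}_p(S)$ and $\Gamma=\mathrm{Aut}(S)_P$, and let $M$ be a $\Gamma$-stable subgroup with $N_S(P)\le M<S$. For $\chi\in\mathrm{Irr}(S)$ and $\psi\in\mathrm{Irr}(M)$, write $\chi\sim\psi$ if $\Gamma_\chi=\Gamma_\psi$ and
$$(S\rtimes\Gamma_\chi,S,\chi)\ge_c(M\rtimes\Gamma_\chi,M,\psi).$$
The latter means that the two triples have associated projective representations with the same factor set on $\Gamma_\chi$ and the same scalars on the centralizer of $S$ [N18, Definition 10.14].

A bijection $\Omega:\mathrm{Irr}_{p'}(S)\to\mathrm{Irr}_{p'}(M)$ is *good* if it is $\Gamma$-equivariant and $\chi\sim\Omega(\chi)$ for all $\chi$. We say that $S$ satisfies **(iGM)** if, for some $M$, there is a good bijection with $\Omega(\chi)(1)\le\chi(1)$ for all $\chi$. Good bijections preserve central characters, and (iGM) passes from the covering groups considered below to their central quotients.

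We use four known results.

* **(F1)** [CS26, Theorem B]. A good bijection exists for $M=N_S(P)$.
* **(F2)** [KS, Theorem 1.1]. If $p$ is odd and $P$ is cyclic, the inductive Alperin–McKay condition holds. In particular, there is a good bijection for $M=N_S(P)$ that respects Brauer's correspondence of blocks.
* **(F3)** [HMN, Theorem 3.5]. If (iGM) holds at $p$ for all such $S$ with cyclic centre, then Theorem A holds at $p$.
* **(F4)** [HMN, Propositions 4.11, 4.13, 4.14 and Theorem 5.1]. Suppose $Z(S)$ is cyclic. Then (iGM) holds if $p=2$, or if $S/Z(S)$ is sporadic, of exceptional Lie type, or of Lie type in characteristic $p$. It also holds if $S$ is an exceptional cover of an alternating group or of a group of Lie type.

**Lemma 2.1.** *Suppose that a good bijection $\Omega$ exists. Let $U\subseteq\mathrm{Irr}_{p'}(S)$ be $\Gamma$-stable, and let $\iota:U\to\mathrm{Irr}_{p'}(M)$ be an equivariant injection with $[\chi_M,\iota(\chi)]=1$ for all $\chi\in U$. Then $\iota$ extends to a good bijection. If $\Omega$ and $\iota$ respect Brauer's correspondence, so does the extension.*

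*Proof.* For $\chi\in U$, restrict a projective representation associated with $\chi$ to $M\rtimes\Gamma_\chi$ and to the $\iota(\chi)$-isotypic subspace. This shows that $\chi\sim\iota(\chi)$.

Associated projective representations are unique up to similarity and multiplication by a scalar function on $\Gamma_\chi$. Hence $\chi\sim\psi$, $\chi'\sim\psi$ and $\chi'\sim\psi'$ together imply $\chi\sim\psi'$.

Now use the standard cancellation argument for finite sets. For $\chi\notin U$, start from $\Omega(\chi)$ and apply $\Omega\iota^{-1}$ until the result lies outside $\iota(U)$. This gives an equivariant bijection between the complements of $U$ and $\iota(U)$ with the required properties. ∎

Taking $U=\{1_S\}$ recovers [HMN, Proposition 4.4].

**Corollary 2.2.** *If every nontrivial irreducible degree of $S$ is at least every irreducible $p'$-degree of $N_S(P)$, then $S$ satisfies (iGM).*

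**Proposition 2.3.** *If $p$ is odd and $P$ is cyclic, then $S$ satisfies (iGM).*

*Proof.* Put $N=N_S(P)$ and $C=C_S(P)=P\times K$. The cyclic $p'$-group $N/C$ acts freely on $\mathrm{Irr}(P)\setminus\{1\}$.

Let $B$ be a block of $S$ with defect group $P$ and Brauer correspondent $b$. Then $\mathrm{Irr}(b)=\mathrm{Irr}(N|\xi)$ for some $\xi\in\mathrm{Irr}(K)$. The characters of $b$ that are nontrivial on $P$ have degree $|N:C|\xi(1)$, which is the largest degree in $b$.

For $\chi\in\mathrm{Irr}(B)$, let $\chi_b$ be the part of $\chi_N$ lying in $b$. A lattice affording $\chi$ has vertex $P$. Its Green correspondent lies in $b$ [NT, Corollary 5.3.11], so $\chi_b\ne0$. Let $U$ consist of those $\chi$, in all such blocks, with $P\le\ker\chi_b$. If $\chi\notin U$, then $\chi(1)$ is at least every degree in $b$.

Let $\chi\in U$, and let $m\geq1$ be the number of irreducible constituents of $\chi_b$, counted with multiplicity. Each of them contains $1_P\times\xi$ exactly once. So $m$ is the generalized decomposition number $d^x_{\chi\xi}$ for a generator $x$ of $P$.

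By Dade's theorem [Da], this number is either $\pm1$ or $\pm\sum_{g\in N_\xi/C}\vartheta^g(x)$ with $1\neq\vartheta\in\mathrm{Irr}(P)$. If $\vartheta$ has order greater than $p$, the sum has trace zero over $\mathbb Q$. If $\vartheta$ has order $p$ and the sum is rational, it equals $-1$. Therefore $m=1$.

Thus $\iota(\chi):=\chi_b$ is irreducible and is afforded by the Green correspondent. Since $N/P$ is a $p'$-group, $\chi_b$ determines that lattice up to isomorphism, and hence determines $\chi$. So $\iota$ is an equivariant injection. Apply Lemma 2.1 and (F2). ∎

## 3. Degree inequalities in classical groups

In this section $p\ge5$, $q$ is a prime power prime to $p$, and $d$ is the order of $q$ modulo $p$. Note that $d\le2$ forces $q\ge4$. Let $\zeta$ be a primitive complex $d$-th root of unity. For Sylow $d$-tori, Jordan decomposition and unipotent characters we refer to [GM].

Let $\mathbf Y$ be a connected reductive group over $\mathbb F_q$ with Frobenius map $F$. We assume that $\mathbf Y$ is *classical*, meaning that its $F$-simple factors have types among $A,{}^2A,B,C,D,{}^2D$. Let $\mathbf S$ be a Sylow $d$-torus of $\mathbf Y$, and put
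$$\mathbf L=C_{\mathbf Y}(\mathbf S),\qquad W_{\mathbf Y}=N_{\mathbf Y}(\mathbf S)^F/\mathbf L^F,\qquad\|\mathbf Y\|=|\mathbf Y^F|_{q'}.$$
Let $w$ be the multiplicity of $\Phi_d$ in the order polynomial of $[\mathbf Y,\mathbf Y]$. The degree polynomial of a unipotent character $\rho$ has the form $D_\rho(x)=c\,x^a\prod_j\Phi_j(x)^{m_j}$ with $c>0$.

**The torus case.** If $\mathbf L$ is a torus then, regarding orders as polynomials in $q$,
$$D_\rho(\zeta)=\langle\rho,R_{\mathbf L}^{\mathbf Y}1\rangle,\qquad \big(\|\mathbf Y\|/|\mathbf L^F|\big)(\zeta)=\pm|W_{\mathbf Y}|.\tag{3.1}$$
These identities are well known [BMM]. To see them, write
$$D_\rho=\sum_{\mathbf T}\pm\langle\rho,R_{\mathbf T}^{\mathbf Y}1\rangle\,\frac{\|\mathbf Y\|}{|N_{\mathbf Y}(\mathbf T)^F|},$$
summed over the classes of $F$-stable maximal tori. Only the term $\mathbf T=\mathbf L$ survives at $\zeta$, and the case $\rho=1$ determines its coefficient.

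If all roots of a polynomial $D$ are zero or roots of unity, then
$$|D(\zeta)|\le|D(q)|\qquad\text{for } q\ge3,\tag{3.2}$$
because $|\zeta-\omega|\le2\le|q-\omega|$ for each root $\omega$.

**The natural module.** Suppose that $d\ge3$ and that $\mathbf Y$ is $GL(V)$ (split or unitary), $Sp(V)$ or $SO(V)$. In characteristic $2$ we replace type $B$ by type $C$. If $\mathbf Y^F=GL_n(\pm q)$, let $b\ge3$ be the order of $\pm q$ modulo $p$. Otherwise let $b\ge4$ be twice the order of $q^2$ modulo $p$. We recall the standard description of $\mathbf S$.

* We have $V=[V,\mathbf S]\oplus V^{\mathbf S}$, and $[V,\mathbf S]$ is a sum of $w$ subspaces of dimension $b$, which we call *blocks*.
* The weights of $\mathbf S$ on $[V,\mathbf S]$ are distinct. Those of one block form a single orbit under $F$ and, outside type $A$, change of sign.
* We have $\mathbf L=\mathbf T\times\mathbf Y'$, where $\mathbf Y'$ is the classical group on $V^{\mathbf S}$ and $\mathbf T$ is a maximal torus of the classical group on $[V,\mathbf S]$.
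* The group $\mathbf T^F$ is a product of $w$ cyclic groups of order divisible by $p$, one for each block.
* The group $W_{\mathbf Y}$ has index at most $2$ in $C_b\wr S_w$.

**Lemma 3.1.** *Suppose that $[\mathbf Y,\mathbf Y]$ is simple, and that $d\le2$ or $w\ge2$. Let $s\in\mathbf L^F$ be semisimple, $\mathbf H=C^\circ_{\mathbf Y}(s)$ and $\mathbf L_{\mathbf H}=C_{\mathbf H}(\mathbf S)$. Then*
$$\frac{\|\mathbf Y\|}{\|\mathbf H\|}\ \ge\ |W_{\mathbf Y}:W_{\mathbf H}|\,\frac{\|\mathbf L\|}{\|\mathbf L_{\mathbf H}\|}.$$

*Proof.* If $d\le2$, then $\mathbf L=\mathbf L_{\mathbf H}$ is a torus. By (3.1), the polynomial $\|\mathbf Y\|/\|\mathbf H\|$ takes the value $\pm|W_{\mathbf Y}:W_{\mathbf H}|$ at $\zeta$. Now apply (3.2).

Let $d\ge3$ and $w\ge2$. Both sides depend only on root systems with their $F$-action. So we may take $\mathbf Y=GL(V)$, $Sp(V)$ or $SO(V)$, provided we only require $F(s)\in sZ(\mathbf Y)$. We may assume $\mathbf H\ne\mathbf Y$.

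Group the eigenspaces of $s$ into orbits under $F$ and, outside type $A$, duality. Let $V_1,\dots,V_k$ be the orbit sums that meet $[V,\mathbf S]$ nontrivially, and let $V_0$ be the sum of the others. Correspondingly $\mathbf H=\mathbf H_0\times\dots\times\mathbf H_k$.

For $i\ge1$, suppose that $V_i$ consists of $j_i$ eigenspaces and contains $w_i$ blocks. Then $\sum w_i=w$, and each of these blocks meets each of these eigenspaces in dimension $b/j_i$. The group $\mathbf H_i^F$ is a general linear, unitary, symplectic or special orthogonal group over an extension of $\mathbb F_q$, and $W_{\mathbf H_i}$ has index at most $2$ in $C_{b/j_i}\wr S_{w_i}$. Put $\sigma=\sum_{i<i'}w_iw_{i'}$. Since $\binom{x+y}{x}\le2^{xy}$,
$$|W_{\mathbf Y}:W_{\mathbf H}|\le2^k\binom{w}{w_1,\dots,w_k}\prod_i j_i^{w_i}\le2^{k+\sigma}\prod_i j_i^{w_i}.\tag{3.3}$$

Put $c(\mathbf X)=|\mathbf X^F|/q^{\dim\mathbf X}$. Let $u$ be the number of positive roots of $\mathbf Y$ that are roots of neither $\mathbf H$ nor $\mathbf L$. Let $\mathbf H_i'$ be the classical subgroup of $\mathbf H_i$ on $V_i^{\mathbf S}$. Then
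$$\frac{\|\mathbf Y\|\,\|\mathbf L_{\mathbf H}\|}{\|\mathbf H\|\,\|\mathbf L\|}=q^u\,\frac{c(\mathbf Y)/c(\mathbf Y')}{\prod_{i=1}^kc(\mathbf H_i)/c(\mathbf H_i')}\ \ge\ 2^{u-2-k}.\tag{3.4}$$
Indeed, by the order formulas each ratio $c(\mathbf X)/c(\mathbf X')$ lies in $[\frac14,1]$ for linear and symplectic groups, in $[\frac34,\frac32]$ for unitary groups, and in $[\frac13,2]$ for orthogonal groups. By (3.3) and (3.4), it suffices to prove
$$E:=u-\sigma-\sum_iw_i\log_2j_i\ \ge\ 2k+2.\tag{3.5}$$

Take an unordered pair of non-opposite weights of $V$ that lie in different eigenspaces of $s$ and are not both in $V^{\mathbf S}$. Their difference gives a root counted by $u$. Each root arises from at most one such pair in type $A$, and from at most two otherwise.

The pairs in $[V,\mathbf S]$ from different $V_i$ therefore contribute at least $b^2\sigma$ roots in type $A$ and $b^2\sigma/2$ otherwise. In both cases this is at least $8\sigma$.

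If $j_i>1$, put $y_i=b-b/j_i\ge\max(2,j_i-1)$, and consider the pairs inside $[V_i,\mathbf S]$.

* In type $A$ they contribute $bw_i^2y_i/2\ge w_i^2y_i$ roots, and $\log_2j_i\le y_i$.
* Otherwise they contribute at least $bw_i(w_iy_i-1)/4\ge w_i(w_iy_i-1)$ roots, and $\log_2j_i\le y_i-1$ because $b\ge4$.

In both cases the contribution is at least $w_i\log_2j_i+2w_i(w_i-1)$. Hence
$$E\ge7\sigma+2\sum_{j_i>1}w_i(w_i-1).$$
If $k\ge2$, then $E\ge7(k-1)\ge2k+2$. If $k=1$ and $j_1>1$, then $E\ge4$. If $k=j_1=1$, then $V_0\ne0$, and pairing a weight of $V_0$ with those of $[V,\mathbf S]$ gives $E=u\ge bw/2\ge4$. This proves (3.5). ∎

**Lemma 3.2.** *If $\mathbf L$ is a torus and $\rho$ is a unipotent character of $\mathbf Y^F$, then $|\langle\rho,R_{\mathbf L}^{\mathbf Y}1\rangle|\le\rho(1)$.*

*Proof.* Unipotent characters are compatible with isogenies, products and restriction of scalars. So we may assume that $\mathbf Y$ is simple, after replacing $q$ by a power and $d$ by the order of that power modulo $p$. By (3.1) and (3.2), we may assume that $q=2$ and $D_\rho(\zeta)\ne0$. Then $d\ge3$.

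Since $D_\rho(\zeta)$ is an integer, taking norms gives
$$|D_\rho(\zeta)|=c\prod_{j\ne d}t_j^{m_j},\qquad t_j=|\mathrm{Res}(\Phi_j,\Phi_d)|^{1/\varphi(d)}.$$
By [Ap], $t_j=r$ if $j/d$ is a positive power of a prime $r$, and $t_j=r^{\varphi(j)/\varphi(d)}\le2$ if $d/j$ is such a power. Otherwise $t_j=1$.

For $j\ge2$ we have $t_j\le\Phi_j(2)$. Indeed $\Phi_6(2)=3$, and $\Phi_j(2)>j$ for the other $j\ge2$ by Zsigmondy's theorem. It remains to show that $t_1^{m_1}\le2^a$.

The exponent $m_1$ is the semisimple $\mathbb F_q$-rank of the cuspidal support of $\rho$. It is zero in split type $A$.

Suppose $d$ is odd. In the other types, the label of $\rho$ reduces to one of size or rank at most $1$ by removing $2d$-hooks (unitary groups) or $d$-hooks (symbols). These operations preserve the $2$-core and the defect, respectively. So $\rho$ lies in the principal series and $m_1=0$.

Suppose $d$ is even. Then $t_1\le\sqrt2$, so we need $m_1\le2a$. This follows from the degree formulas in [Ca, §§13.7–13.8], which show that $a$ is at least the corresponding exponent for the cuspidal support.

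* For a partition whose $2$-core has $h$ rows, $m_1=\lfloor h(h+1)/4\rfloor$ and $a\ge\binom{h+1}3$.
* For a symbol of defect $\delta\le2$, we have $m_1=0$.
* For a symbol of defect $\delta\ge3$, we have $m_1\le\lfloor\delta^2/4\rfloor$ and $a\ge\binom{\delta-1}2$. ∎

**Lemma 3.3.** *Suppose that $[\mathbf Y,\mathbf Y]$ is simple, $w\ge2$ and $\mathbf L$ is a torus. Then $|{}^*R^{\mathbf Y}_{\mathbf L}(\alpha)(z)|\le\alpha(1)$ for all $\alpha\in\mathrm{Irr}(\mathbf Y^F)$ and $z\in\mathbf L^F$.*

*Proof.* Lusztig restriction commutes with restriction from a regular embedding. Moreover, characters that are conjugate under diagonal automorphisms have the same Lusztig restriction to a maximal torus. So we may assume that $Z(\mathbf Y)$ is connected.

Let $\alpha$ have Jordan label $(s,\rho)$, and put $\mathbf H=C_{\mathbf Y^*}(s)$. If ${}^*R^{\mathbf Y}_{\mathbf L}\alpha\ne0$, we may take $s\in\mathbf L^{*F}$. By conjugacy of the Sylow $d$-tori of $\mathbf H$, the conjugates of $s$ in $\mathbf L^{*F}$ form a single $W_{\mathbf Y^*}$-orbit. Lemmas 3.1 and 3.2 now give
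$$\sum_{\vartheta\in\mathrm{Irr}(\mathbf L^F)}|\langle\alpha,R_{\mathbf L}^{\mathbf Y}\vartheta\rangle|=|W_{\mathbf Y^*}:W_{\mathbf H}|\,|\langle\rho,R^{\mathbf H}_{\mathbf L^*}1\rangle|\le\frac{\|\mathbf Y^*\|}{\|\mathbf H\|}\rho(1)=\alpha(1).$$
The left side bounds every value of ${}^*R^{\mathbf Y}_{\mathbf L}\alpha$. ∎

For unipotent characters we can now drop the assumption that $\mathbf L$ is a torus.

**Proposition 3.4.** *For every classical $\mathbf Y$ and every unipotent character $\rho$ of $\mathbf Y^F$,*
$$|{}^*R^{\mathbf Y}_{\mathbf L}(\rho)(1)|\le\rho(1).$$

*Proof.* As in Lemma 3.2, we may assume that $\mathbf Y$ is $GL(V)$, $Sp(V)$ or $SO(V)$. If $d\le2$, that lemma applies. If $d\ge3$ and $w=0$, then $\mathbf L=\mathbf Y$. So let $d\ge3$ and $w\ge1$.

Choose $z\in\mathbf T^F$ acting with order $p$ on each block. The constituents of ${}^*R^{\mathbf Y}_{\mathbf L}\rho$ are unipotent and $z$ is central in $\mathbf L$, so
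$${}^*R^{\mathbf Y}_{\mathbf L}(\rho)(1)={}^*R^{\mathbf Y}_{\mathbf L}(\rho)(z).$$
The character formula [DM, Proposition 12.2] expresses the right side through Green functions of $C^\circ_{\mathbf Y}(z)$ and the values $\rho(zv)$ for unipotent $v\in C^\circ_{\mathbf Y}(z)^F$. Hence
$${}^*R^{\mathbf Y}_{\mathbf L}(\rho)(z)={}^*R^{\mathbf X}_{\mathbf L}(\rho|_{\mathbf X^F})(z)$$
for every $F$-stable connected reductive subgroup $\mathbf X$ containing $C^\circ_{\mathbf Y}(z)$.

On each block, $z$ has $b$ distinct eigenvalues, none equal to $1$. If $w=1$, we can therefore take $\mathbf X=\mathbf L$. The value is then $\rho(z)$, and the bound follows.

If $w\ge2$, take $\mathbf X=\mathbf K\times\mathbf Y'$, where $\mathbf K$ is the classical group on $[V,\mathbf S]$. Write $\rho|_{\mathbf X^F}=\sum_i\alpha_i\times\gamma_i$ as a sum of irreducible characters. Since $C_{\mathbf K}(\mathbf S)=\mathbf T$, Lemma 3.3 gives
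$$|{}^*R^{\mathbf Y}_{\mathbf L}(\rho)(z)|\le\sum_i|{}^*R^{\mathbf K}_{\mathbf T}(\alpha_i)(z)|\,\gamma_i(1)\le\sum_i\alpha_i(1)\gamma_i(1)=\rho(1).\qquad∎$$

## 4. The inductive condition for classical groups

**Theorem 4.1.** *Let $\mathbf G$ be a simple simply connected classical group over $\mathbb F_q$ such that $G=\mathbf G^F$ is quasisimple and $G\ne SL_4(2)$. Then $G$ satisfies (iGM) for every odd prime $p\nmid q$ dividing $|G|$.*

The group $SL_4(2)\cong A_8$ is covered by Theorem 5.1.

By Proposition 2.3 we may assume that $P$ is not cyclic. Define $d$, $\mathbf S$ and $W=W_{\mathbf G}$ as in Section 3, and put $N=N_G(\mathbf S)$. By [Ma, Theorem 5.14] we may assume $N_G(P)\le N$. The only exceptions have $p=3$ and either $G=SL_3(q)$ with $q\equiv4,7\pmod 9$, or $G=SU_3(q)$ with $q\equiv2,5\pmod9$.

Let $\delta(G)$ be the smallest nontrivial irreducible degree of $G$. All lower bounds for $\delta(G)$ below come from [TZ].

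### The prime 3

Here $d\le2$, so $C_G(\mathbf S)$ is abelian. If $N_G(P)\le N$, Itô's theorem shows that every $3'$-degree of $N_G(P)$ divides
$$\nu(W):=|N_W(Q):Q|,\qquad Q\in\mathrm{Syl}_3(W).$$
If $m=\sum a_i3^i$ in base $3$, then
$$\nu(S_m)=\prod_i2^{ia_i}a_i!\le2^{m/2},\qquad\nu(C_2\wr S_m)=\prod_i2^{(i+1)a_i}a_i!.$$
The second number equals $8$ for $m=2$ and $4$ for $m=3$, and it is at most $2^m$ for $m\ge4$. Corollary 2.2 now applies in every case, as follows.

* **$SL_3(q)$ and $SU_3(q)$.** Here $W=S_3$ and $\delta(G)>8$. In the two exceptional families, $P$ is extraspecial of order $27$ and $N_G(P)/P$ embeds in $SL_2(3)$. So the local $3'$-degrees are at most $8$ in all cases.
* **$SU_n(2)$ with $n\ge4$.** Here $W=S_n$ and $\delta(G)\ge(2^n-2)/3\ge2^{n/2}$.
* **The other $SL_n(q)$ and $SU_n(q)$ with $n\ge4$.** Here $W$ is $S_n$ or $C_2\wr S_{\lfloor n/2\rfloor}$, and $\delta(G)\ge2^n-2\ge2^{n/2+1}$.
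* **Types $B,C,D,{}^2D$ of rank $n$.** Here $W$ has index at most $2$ in $C_2\wr S_m$ for some $m\le n$. We have $\delta(G)\ge12$ for $n=2$, $\delta(G)\ge7$ for $n=3$ (where $m=3$), and $\delta(G)\ge2^n$ for $n\ge4$.

### Primes at least 5

Since $P$ is not cyclic, $w\ge2$. We first remove two families with extra graph automorphisms. In both, $C_G(\mathbf S)$ is abelian, so Corollary 2.2 applies once $|W|\le\delta(G)$.

* For $Sp_4(2^f)$ we have $|W|=8<\delta(G)$.
* For $\mathrm{Spin}_8^+(q)$, either $d=4$ and $|W|=16<28\le\delta(G)$, or $d\le2$, $q\ge4$ and $|W|=192<\delta(G)$.

In all remaining cases $G$ is the universal cover of $G/Z(G)$. Let $\mathbf G\subseteq\widetilde{\mathbf G}$ be a regular embedding. Put $\widetilde G=\widetilde{\mathbf G}^F$, $\widetilde N=N_{\widetilde G}(\mathbf S)$, $\widetilde C=C_{\widetilde G}(\mathbf S)$ and $\mathbf Y=\widetilde{\mathbf G}^*$. We use the notation of Section 3 for $\mathbf Y$.

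The proof of the McKay conjecture constructs a good bijection $\Omega:\mathrm{Irr}_{p'}(G)\to\mathrm{Irr}_{p'}(N)$ from a bijection
$$\widetilde\Omega:\mathrm{Irr}(\widetilde G\mid\mathrm{Irr}_{p'}(G))\to\mathrm{Irr}(\widetilde N\mid\mathrm{Irr}_{p'}(N)).$$
We need two properties of this construction.

1. Restriction from $\widetilde G$ to $G$ and from $\widetilde N$ to $N$ is multiplicity-free. The map $\widetilde\Omega$ commutes with multiplication by $\mathrm{Irr}(\widetilde G/G)=\mathrm{Irr}(\widetilde N/N)$. If $\widetilde\chi$ lies over $\chi$, then $\widetilde\Omega(\widetilde\chi)$ lies over $\Omega(\chi)$.

2. Each $\widetilde\chi$ in the domain has a Jordan label $(s,\rho)$ with $s\in\mathbf L^F$. Put $\mathbf H=C_{\mathbf Y}(s)$. Then $\rho$ lies in a $d$-Harish-Chandra series $(\mathbf L_{\mathbf H},\lambda)$, where it is labelled by some $\eta\in\mathrm{Irr}(W_{\mathbf H}(\lambda))$, and
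$$\widetilde\Omega(\widetilde\chi)=\mathrm{Ind}_{\widetilde N_\xi}^{\widetilde N}(\widehat\xi\,\eta).$$
Here $\xi\in\mathrm{Irr}(\widetilde C)$ has Jordan label $(s,\lambda)$, the character $\widehat\xi$ extends $\xi$, and $\widetilde N_\xi/\widetilde C\cong W_{\mathbf H}(\lambda)$.

The map $\widetilde\Omega$ originates in [Ma] and is constructed in this form in [CS13, §4] and [CS17a, §6]. The passage to $\Omega$ is the proof of [S12, Theorem 2.12]; see [CS19, Theorem 2.4]. The required hypotheses are verified in [CS13, CS17a, CS17b, CS19, MS, S23, CS26]. In type $D$, [CS26] treats cyclic Sylow subgroups by a different method, but we have already excluded that case.

By [BMM, Theorem 3.2], ${}^*R^{\mathbf H}_{\mathbf L_{\mathbf H}}\rho$ is $\pm\eta(1)$ times the sum of the $W_{\mathbf H}$-conjugates of $\lambda$. Lemma 3.1 and Proposition 3.4 therefore give
$$\begin{aligned}\widetilde\Omega(\widetilde\chi)(1)&=|W_{\mathbf Y}:W_{\mathbf H}(\lambda)|\,\frac{\|\mathbf L\|}{\|\mathbf L_{\mathbf H}\|}\,\lambda(1)\eta(1)\\&=|W_{\mathbf Y}:W_{\mathbf H}|\,\frac{\|\mathbf L\|}{\|\mathbf L_{\mathbf H}\|}\,\big|{}^*R^{\mathbf H}_{\mathbf L_{\mathbf H}}(\rho)(1)\big|\ \le\ \frac{\|\mathbf Y\|}{\|\mathbf H\|}\rho(1)=\widetilde\chi(1).\end{aligned}$$

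By property 1, the ratios $\widetilde\chi(1)/\chi(1)$ and $\widetilde\Omega(\widetilde\chi)(1)/\Omega(\chi)(1)$ both equal the order of the stabilizer of $\widetilde\chi$ in $\mathrm{Irr}(\widetilde G/G)$. Hence $\Omega(\chi)(1)\le\chi(1)$. This proves Theorem 4.1. ∎

## 5. Alternating groups and their double covers

**Theorem 5.1.** *For $n\ge7$ and odd $p\le n$, the group $2.A_n$ satisfies (iGM).*

We start with fresh notation. Let $e=p^k$ be the largest power of $p$ not exceeding $n$, and write
$$n=n_0+r,\qquad n_0=ae,\qquad1\le a<p,\qquad0\le r<e.$$
Then $n_0\ge5$. Let $Q\in\mathrm{Syl}_p(S_{n_0})$, $R=N_{S_{n_0}}(Q)$ and $M=R\times S_r$. The group $M$ contains a Sylow $p$-normalizer of $S_n$. By [O76],
$$R/Q'\cong A\wr S_a,\qquad A=(C_p\rtimes C_{p-1})^k.$$
So $\mathrm{Irr}_{p'}(R)=\mathrm{Irr}(A\wr S_a)$ is labelled by the multipartitions of $a$ indexed by $\mathrm{Irr}(A)$. The sign character restricts to a nontrivial character $\tau$ on each copy of $A$. Put $L=(p-1)^k\le e-1$. This is the number of linear characters of $A$.

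Hats denote preimages in a double cover $\widehat S_n$. It suffices to find a bijection $\mathrm{Irr}_{p'}(\widehat S_n)\to\mathrm{Irr}_{p'}(\widehat M)$ that preserves central characters, commutes with multiplication by $\mathrm{sgn}$, and does not increase degrees. Clifford theory then gives an equivariant bijection between the even subgroups that preserves central characters and does not increase degrees. It is good because $\mathrm{Out}(2.A_n)$ is cyclic [CS26, §1.4].

Conversely, (F1) for $2.A_{n_0}$ and Clifford theory give the following.

**(5.1)** *There is a bijection $\mathrm{Irr}_{p'}(\widehat S_{n_0})\to\mathrm{Irr}_{p'}(\widehat R)$ that preserves central characters and commutes with $\mathrm{sgn}$.*

### Non-spin characters

Let $f^\lambda$ and $f^{\lambda/\mu}$ denote numbers of standard tableaux. For $|\kappa|<e$, let $\mathcal B_\kappa$ be the set of partitions of $n_0+|\kappa|$ with $e$-core $\kappa$. By Macdonald's criterion [O93, §6], $\mathrm{Irr}_{p'}(S_n)$ is labelled by the union of the $\mathcal B_\kappa$ with $\kappa\vdash r$ and $p\nmid f^\kappa$.

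As shown in [Gi], every degree in $\mathrm{Irr}_{p'}(R)$ is at most
$$\beta:=L^a\max_{\nu\vdash a}f^\nu\le L^a\sqrt{a!}.$$
Indeed, $A$ has one irreducible character of degree $L$, and all others have degree at most $L/(p-1)$. A multipartition with $a_1$ nodes at the first character has at most $(a!/a_1!)\max f^\nu\le(p-1)^{a-a_1}\max f^\nu$ standard tableaux.

For $\mu\vdash n_0$, put $m(\mu)=n_0-\max(\mu_1,\mu_1')$. Following [Gi], we use Rasala's bound [Ra, Theorem F]: if $1\le t\le n_0/2$ and $m(\mu)\ge t$, then
$$f^\mu\ge\min\big(f^{(n_0-t,t)},f^{(\lceil n_0/2\rceil,\lfloor n_0/2\rfloor)}\big).\tag{5.2}$$

**Lemma 5.2.** *If $\mu\vdash n_0$ and $m(\mu)\ge2a-1$, or if $e=3$ and $m(\mu)\ge1$, then $f^\mu\ge\beta$. Moreover, there is a bijection $\omega:\mathcal B_\varnothing\to\mathrm{Irr}_{p'}(R)$ with $\omega(\mu')=\omega(\mu)\,\mathrm{sgn}$ and $\omega(\mu)(1)\le f^\mu$.*

*Proof.* In each case below we find $m_0\le\min(2a-1,(n_0-1)/2)$ with two properties.

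* (a) If $m(\mu)\ge m_0$, then $f^\mu\ge\beta$.
* (b) To the partitions $\mu=(n_0-m,\nu)$ with $|\nu|=m<m_0$ we can assign characters $\psi_\nu\in\mathrm{Irr}_{p'}(R)$ with $\psi_\nu(1)\le f^\mu$, such that all the $\psi_\nu$ and $\psi_\nu\,\mathrm{sgn}$ are distinct.

The partitions in (b) are not self-conjugate. For those in $\mathcal B_\varnothing$, set $\omega(\mu)=\psi_\nu$ and $\omega(\mu')=\psi_\nu\,\mathrm{sgn}$. By (5.1) this extends to a sign-equivariant bijection, and by (a) any such extension works.

*Case 1: $a=1$ or $e\in\{3,9\}$.* Here $\beta\le n_0-1$, so $m_0=1$ works, with $\psi_\varnothing=1_R$.

*Case 2: $e=5$ and $a\in\{2,3,4\}$.* Take $m_0=3$. The values of $\beta$ are $16,128,768$, while (5.2) gives the bounds $42,350,950$. This proves (a). There are four partitions $\nu$ with $|\nu|\le2$, and $R$ has eight linear characters. This proves (b).

*Case 3: all other cases.* Here $e\ge7$, $L\ge6$ and $a\ge2$. Take $m_0=2a-1$, and put $g=f^{(e-2,2)}=e(e-3)/2$.

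View two-row tableaux as ballot paths, and concatenate $a$ paths of length $e$. For $t\le2a-1$ this gives
$$f^{(n_0-t,t)}\ge g^{\lfloor t/2\rfloor}(e-1)^{t-2\lfloor t/2\rfloor}.\tag{5.3}$$
Using paths that go alternately from height $0$ to $1$ and from $1$ to $0$ gives $f^{(\lceil n_0/2\rceil,\lfloor n_0/2\rfloor)}\ge C^a$, where $C$ is the Catalan number of index $(e+1)/2$. For $e\ge7$ we have $C\ge g$. By (5.2), the right side of (5.3) is thus a lower bound for $f^\mu$ whenever $m(\mu)\ge t$.

The arithmetic–geometric mean inequality gives $a!\le((a+2)/2)^{a-1}\le((e+1)/2)^{a-1}$. Also $(e-1)\sqrt{(e+1)/2}\le g$ for $e\ge7$. Hence $\beta\le(e-1)g^{a-1}$, which proves (a).

For (b), choose linear characters $\vartheta_1,\vartheta_2,\vartheta_3$ of $A$ in distinct cosets of $\langle\tau\rangle$. Let $\nu\vdash m\le2a-2$ have $2$-quotient $(\nu^0,\nu^1)$ and a $2$-core with $c$ rows. Put $j=c+|\nu^0|+|\nu^1|$. Since $m=c(c+1)/2+2|\nu^0|+2|\nu^1|$, we have $j\le\lceil m/2\rceil\le a-1$.

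Let $\psi_\nu$ be labelled by the multipartition with components
$$(a-j,1^c),\quad\nu^0,\quad\nu^1$$
at $\vartheta_1,\vartheta_2,\vartheta_3$. This label determines $\nu$. The label of $\psi_\nu\,\mathrm{sgn}$ is supported on the $\vartheta_i\tau$, so the required characters are distinct. A tableau of this shape is determined by its $j$ entries outside the first row of the first component. Hence
$$\psi_\nu(1)\le a^j\le(e-1)^{\lceil m/2\rceil}\le f^\mu.\qquad∎$$

**Lemma 5.3.** *For $|\kappa|<e$ there are linear isomorphisms $\Psi_\kappa:\mathbb Q\mathcal B_\varnothing\to\mathbb Q\mathcal B_\kappa$, compatible with conjugation of partitions, such that $\mu\subseteq\lambda$ and $f^\lambda\ge f^\mu f^\kappa$ whenever $\lambda$ occurs in $\Psi_\kappa(\mu)$.*

*Proof.* On the vector space spanned by all partitions, let $F_i$ add and $E_i$ remove a node of residue $i$ modulo $e$ in all possible ways. These are the usual Fock space operators, and they generate a locally finite action of $\mathfrak{sl}_2$. The weight of a partition is its number of addable $i$-nodes minus its number of removable $i$-nodes, and this depends only on its $e$-core. Recall also that partitions of equal size have the same $e$-core exactly when they have the same multiset of residues.

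Suppose that $\kappa$ is obtained from $\kappa^-$ by adding an $i$-node. Since $|\kappa|<e$, the addable and removable nodes of $\kappa^-$ have distinct residues. So $\mathbb Q\mathcal B_{\kappa^-}$ has weight $1$ and $\mathbb Q\mathcal B_\kappa$ has weight $-1$. The operators $F_i$ and $E_i$ map these spaces into each other, and they are injective on them by $\mathfrak{sl}_2$-theory. Thus $F_i:\mathbb Q\mathcal B_{\kappa^-}\to\mathbb Q\mathcal B_\kappa$ is an isomorphism.

Take a standard tableau $T$ of shape $\kappa$ with residue sequence $i_1,\dots,i_h$, and put $\Psi_\kappa=F_{i_h}\cdots F_{i_1}$. Any two standard tableaux of shape $\kappa$ are linked by swaps of consecutive entries that preserve standardness. In such a swap the two contents differ by at least $2$ and at most $e-2$. The residues are therefore neither equal nor adjacent, and the two operators commute. So $\Psi_\kappa$ does not depend on $T$. In particular, conjugation carries $\Psi_\kappa$ to $\Psi_{\kappa'}$.

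If $\lambda$ occurs in $\Psi_\kappa(\mu)$, there is a residue-preserving bijection from the nodes of $\kappa$ to those of $\lambda/\mu$ that carries $T$ to a standard tableau. Each swap above keeps the image standard, because nodes with non-adjacent residues are not adjacent. So every standard tableau of shape $\kappa$ is carried to a standard tableau. Hence $f^\lambda\ge f^\mu f^{\lambda/\mu}\ge f^\mu f^\kappa$. ∎

For each $\kappa\vdash r$ we now choose a bijection $\mathcal B_\kappa\to\mathcal B_\varnothing$, $\lambda\mapsto\lambda^\circ$, compatibly with conjugation. We then send
$$\chi^\lambda\mapsto\omega(\lambda^\circ)\times\chi^\kappa.$$
By Lemmas 5.2 and 5.3, the degree does not increase if $\lambda$ occurs in $\Psi_\kappa(\lambda^\circ)$, or if $f^\lambda\ge\beta f^\kappa$.

If $\kappa\ne\kappa'$, a nonzero term of $\det\Psi_\kappa$ gives a suitable bijection. We use its conjugate for $\kappa'$.

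Let $\kappa=\kappa'$. Then $\Psi_\kappa$ restricts to an isomorphism between the $(-1)$-eigenspaces of conjugation, which have bases $\mu-\mu'$ and $\lambda-\lambda'$. A nonzero term of its determinant matches the non-self-conjugate pairs. We can orient each match so that $\lambda$ occurs in $\Psi_\kappa(\lambda^\circ)$.

Equally many self-conjugate partitions remain on each side, and we match them arbitrarily. This is allowed because $f^\lambda\ge\beta f^\kappa$ whenever $\lambda=\lambda'\in\mathcal B_\kappa$, as we now check.

* If $a=1$, then $\lambda/\kappa$ is a symmetric rim hook. It has $(e-1)/2$ pairs of mirror nodes, and each pair can be filled consecutively in either order. So $f^{\lambda/\kappa}\ge2^{(e-1)/2}\ge e-1\ge\beta$.
* If $a\ge2$, choose $\mu$ such that $\lambda$ occurs in $\Psi_\kappa(\mu)$. Then $\mu_1,\mu_1'\le\lambda_1\le(n_0+e)/2$, so $m(\mu)\ge(a-1)e/2$. This is positive, and it exceeds $2a-2$ if $e\ge5$. Lemmas 5.2 and 5.3 give $f^\lambda\ge f^\mu f^\kappa\ge\beta f^\kappa$.

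This completes the non-spin case.

### Spin characters

For an irreducible spin character $\chi$, put $\epsilon(\chi)=0$ if $\chi\,\mathrm{sgn}=\chi$ and $\epsilon(\chi)=1$ otherwise. Put $D(\chi)=2^{\epsilon(\chi)/2}\chi(1)$. We call $\{\chi,\chi\,\mathrm{sgn}\}$ a *class*. It suffices to match the classes of $p'$-degree so that $\epsilon$ is preserved and $D$ does not increase. We use the following standard facts [HH, MO, O93].

* The classes of $\widehat S_n$ are labelled by the strict partitions $\lambda$ of $n$. We have $\epsilon(\lambda)\equiv n-\ell(\lambda)\pmod2$ and $D(\lambda)=2^{(n-\ell(\lambda))/2}g^\lambda$, where $g^\lambda$ counts shifted standard tableaux.
* The class $\lambda$ has $p'$-degree exactly when its $e$-bar core $\kappa$ has size $r$ and labels a class of $p'$-degree.
* The classes of $\widehat M$ correspond to pairs $(\psi,\kappa)$ of classes of $\widehat R$ and $\widehat S_r$. Under this correspondence $\epsilon$ is additive modulo $2$ and $D$ is multiplicative.
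* The $e$-bar quotient gives a bijection from the strict partitions of $n$ with a given bar core $\kappa\vdash r$ to those of $n_0$ with empty bar core. It preserves the number of parts divisible by $e$, and this number is congruent to $t:=\ell(\lambda)-\ell(\kappa)$ modulo $2$.

Fix $\kappa$. By the last fact and (5.1), there is a bijection $\lambda\mapsto\psi$ from the strict partitions of $n$ with bar core $\kappa$ to the spin classes of $\widehat R$ of $p'$-degree, with
$$\epsilon(\psi)\equiv n_0-t\equiv\epsilon(\lambda)-\epsilon(\kappa)\pmod 2.$$
We show that any such bijection satisfies $D(\psi)\le D(\lambda)/D(\kappa)$.

*Lower bound.* We claim that $g^{\lambda/\kappa}\ge2^{\lfloor t/2\rfloor}$. This is clear for $t\le1$. For $t\ge3$, the shape $\lambda/\kappa$ contains a shifted staircase with $t$ rows. This staircase has at least $2^{t-2}$ standard orderings, and each extends to one of $\lambda/\kappa$.

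For $t=2$ we need two incomparable nodes. The last two rows contain such a pair unless their lengths are $2$ and $1$. In that case, since $n_0>3$, the last node of some earlier row lies in $\lambda/\kappa$. It is incomparable with the first node of the row of length $2$. This proves the claim, and hence
$$\frac{D(\lambda)}{D(\kappa)}\ge2^{(n_0-t)/2}g^{\lambda/\kappa}\ge\begin{cases}2^{n_0/2}&t\text{ even},\\2^{(n_0-1)/2}&t\text{ odd}.\end{cases}\tag{5.4}$$

*Upper bound.* The character $\psi$ lies over an $R$-orbit $\mathcal O$ of linear characters of $Q$. The group $A$ has one orbit of length $L$ on $\mathrm{Irr}(C_p^k)$, and its other orbits have length at most $L/(p-1)$. As in the bound for $\beta$, it follows that $|\mathcal O|\le L^a$. The squares of the degrees of the spin characters over $\mathcal O$ sum to $|\mathcal O||R:Q|$. Therefore
$$D(\psi)^2\le|\mathcal O|\,L^aa!\le L^{2a}a!.\tag{5.5}$$
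Also $\psi(1)$ divides $|R:Q|=L^aa!$, by Itô's theorem.

*Comparison.* Put $x=2^e/L^2$. By (5.4) and (5.5), we are done if $x^a\ge2\cdot a!$.

* For $e\ge9$ this holds because $x\ge2(e-1)\ge2a$.
* For $e=7$ we have $x>7/2$, and it holds for all $a\le6$.
* For $e\in\{3,5\}$ we have $x=2$, and it holds for $a\le2$.

Two cases remain.

If $e=5$ and $a=3$, then $\psi(1)$ divides $384$ and is at most $156$, so $\psi(1)\le2^7$. Since $\epsilon(\psi)\equiv15-t$, the bound (5.4) suffices.

If $e=5$ and $a=4$, then $\psi(1)$ divides $6144$ and $D(\psi)<1255$. If $\epsilon(\psi)=0$, then $t$ is even and $\psi(1)\le2^{10}$, as required. If $\epsilon(\psi)=1$, we need $\psi(1)\le2^9$, and the only other possibility is $\psi(1)=768$.

Suppose this occurs. The orbit lengths are $1,16,96,256,256$, so (5.5) forces $|\mathcal O|=256$. The stabilizer modulo $Q$ is then $S_3\times C_4$ or $S_4$, and its double cover has an irreducible spin character of degree $3$.

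For $S_3\times C_4$ this contradicts Itô's theorem. For $S_4$, a double transposition acts on the $20$ points as a product of ten transpositions, so its lifts square to the central involution. One lift lies in the derived subgroup and so has determinant $1$. But the central involution has determinant $(-1)^3$, a contradiction.

This proves Theorem 5.1. ∎

## 6. Proofs of the main results

**Proof of Theorem A.** By (F3), (F4) and the classification, it remains to prove (iGM) for odd $p$ and the central quotients of two families: the groups $2.A_n$ with $n\ge7$, and the simply connected classical groups in characteristic different from $p$. Here we regard $2.A_5=SL_2(5)$ and $2.A_6=SL_2(9)$ as groups of Lie type. Theorems 4.1 and 5.1 cover both families. ∎

**Proof of Corollary B.** The inequality follows from Theorem A. Equality holds exactly when $\Omega$ preserves all degrees, and this condition does not depend on $f$. For $f(x)=x^2$, equality is equivalent to the existence of a normal complement to $N_G(P)$, by [HMN, Proposition 3.2]. ∎

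**Proof of Proposition C.** Let $\Sigma(X)$ be the sum of the squares of the odd irreducible degrees of a finite group $X$. It is multiplicative on direct products.

Let $s$ be a power of $2$ and $r$ an odd prime dividing $s^2-1$. Put $X(r,s)=\mathbb F_s^2\rtimes D_{2r}$, where $D_{2r}\le SL_2(s)$ is dihedral of order $2r$. The subgroup of order $r$ fixes no nontrivial character of $\mathbb F_s^2$, and each involution of $D_{2r}$ fixes $s-1$ of them. So there are $s-1$ orbits of length $r$, and each gives two irreducible characters of degree $r$. The only other characters of odd degree are the two linear ones. Hence
$$\Sigma(X(r,s))=2\big(1+r^2(s-1)\big).$$
In particular,
$$\Sigma(X(11,2^5))=2^4\cdot7\cdot67,\qquad\Sigma(X(7,2^{18}))=2^5\cdot11\cdot72983.$$
Let $m=67\cdot72983$ and $G=X(11,2^5)\times X(7,2^{18})\times D_{2m}$. Since $\Sigma(D_{2m})=2$, we get $\Sigma(G)_{2'}=77m=|G|_{2'}$. The group $G$ is solvable and has no normal Sylow $2$-subgroup. ∎

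This example does not decide whether the full multiset of character degrees determines the normality of $P$.
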